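# The Ramsey threshold of random 3-uniform hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conlon asked for the threshold at which every $r$-colouring of the random 3-uniform hypergraph contains a monochromatic copy of a fixed 3-graph $H$. We determine it for all $r\ge2$ and all $H$ with $m_3(H)\ne1$, and also for all linear $H$. In particular, the threshold is $n^{-1/m_3(H)}$ for every strictly balanced $H$ with at least three edges. This is the 3-uniform analogue of the Rödl–Ruciński theorem; the corresponding statement is false in every higher uniformity. One explicit class of non-linear 3-graphs with $m_3(H)=1$ remains open.

## 1. Introduction

We identify a 3-graph with its edge set. For an edge set $A$, let $V(A)$ be the set of vertices it covers and let $v(A)=|V(A)|$. Put
$$m(G)=\max_{\emptyset\ne A\subseteq G}\frac{|A|}{v(A)},\qquad m_3(H)=\max_{J\subseteq H,\ |J|\ge2}\frac{|J|-1}{v(J)-3}.$$
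A *core* of $H$ is an inclusion-minimal $J$ attaining the second maximum, and $H$ is *strictly balanced* if it is its own core. We write $G\to(H)_r$ if every $r$-colouring of the edges of $G$ contains a monochromatic copy of $H$. Let $\mathbb G=G^{(3)}(n,p)$ be the binomial random 3-graph.

### Previous results

Rödl and Ruciński [14] determined the corresponding threshold for graphs. It is $n^{-1/m_2(H)}$ whenever $H$ is not a forest, that is, whenever $H$ has a core with at least three edges.

Friedgut, Rödl and Schacht [7] and Conlon and Gowers [4] extended the upper bound to hypergraphs. We use it in the following form.

**The 1-statement.** *If $H$ has a vertex of degree at least two and $r\ge 2$, then there is $C$ such that a.a.s. $\mathbb G\to(H)_r$ for $p\ge Cn^{-1/m_3(H)}$.*

A matching lower bound was known in these cases:

- complete hypergraphs, by Nenadov, Person, Škorić and Steger [11];
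- some further special classes, by Thomas [15];
- 3-graphs with $m_3(H)>1$ having a core $J$ with weak chromatic number at least 4 or with $m(J)>v(J)+1$, by Bowtell, Hancock and Hyde [2].

For every uniformity $k\ge4$, Gugelmann, Nenadov, Person, Škorić, Steger and Thomas [8] showed that $n^{-1/m_k(H)}$ need not be the threshold. It fails already for the strictly balanced $k$-graph with three edges on $k+1$ vertices. In his 2026 survey, Conlon [3, Problem 2.3] asks for the threshold for all 3-uniform $H$ and all $r\ge2$.

### New results

**Theorem 1.** *Let $r\ge2$, and let $H$ be a 3-graph having a core with at least three edges. Then*
$$\lim_{n\to\infty}\Pr[\mathbb G\to(H)_r]=\begin{cases}0&\text{if }p=o(n^{-1/m_3(H)}),\\1&\text{if }p\ge Cn^{-1/m_3(H)}.\end{cases}$$
*If $m_3(H)>1$, the limit is $0$ already for $p\le cn^{-1/m_3(H)}$, where $c=c(H)>0$.*

A core with two edges has density $1/3$, $1/2$ or $1$. So Theorem 1 applies to every $H$ with $m_3(H)\notin\{1/3,1/2,1\}$. It also applies to every $H$ with $m_3(H)=1$ that is *linear*, meaning that any two edges share at most one vertex.

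Theorem 1 follows from a deterministic result.

**Theorem 2.** *Let $H$ be strictly balanced with at least three edges, and suppose $G\to(H)_2$. Then $m(G)\ge m_3(H)$. The inequality is strict if $m_3(H)>1$.*

Two-edge cores need some more terminology. A *star* is a linear 3-graph whose edges share a vertex. A *book* is a 3-graph whose edges share a pair of vertices. *Tight components* are the classes of edges connected by the relation of sharing a pair.

**Theorem 3.** *Let $r\ge2$.*

*(a) Suppose $m_3(H)\le1/2$. If $H$ is a vertex-disjoint union of stars with maximum degree $\Delta$, then the threshold for $\mathbb G\to(H)_r$ is $n^{-2-1/(r(\Delta-1)+1)}$. Otherwise it is $n^{-2}$.*

*(b) If $m_3(H)=1$ and some tight component of $H$ is not a union of at most two books, then the threshold is $n^{-1}$.*

**What remains open.** These theorems answer Conlon's problem unless all of the following hold: $m_3(H)=1$, every core has two edges, and every tight component is a union of at most two books. We do not determine the threshold in this class. The formula $n^{-1/m_3(H)}$ can fail there. For example, a large book is Ramsey for a small one, and every fixed book appears at some $p=n^{-1-\varepsilon}$.

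### Method

We adapt the scheme that Alon, Morris and Samotij [1] used for the two-round triangle game. They split the random graph into sparse *collages*, give vertices positive weight and edges negative weight, and use discharging to find a *removable* set of edges in a minimal counterexample. Their use of discharging builds on [6].

Their discharging rules are tailored to triangles. To handle arbitrary $H$, we use the submodularity of the total weight to locate removable sets, and we colour those sets by matroid partition. Decompositions into sparse subgraphs were used for graph Ramsey thresholds in [9, 12, 14]. The 3-graph with three edges on four vertices needs a separate argument, using cyclic covers.

## 2. Collages

Let $H$ be strictly balanced, with $e$ edges, $h$ vertices and $d=m_3(H)>1/2$. A *copy* always means a copy of $H$. A *collage* is a nonempty edge set $C$ such that the hypergraph on ground set $C$, whose hyperedges are the copies contained in $C$, is connected.

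Reductions like the next lemma appear in [11, 15]. We give a short proof following the exploration in [1].

**Lemma 4.** *There is $c_0>0$ such that, for $p\le c_0n^{-1/d}$, a.a.s. every collage $C\subseteq\mathbb G$ has $m(C)\le d$. For $p=o(n^{-1/d})$, a.a.s. every collage has $m(C)<d$.*

*Proof.* Put $\delta(A)=d\,v(A)-|A|$. If $A$ is a nonempty proper subset of a collage $C$, some copy $K\subseteq C$ shares an edge with $A$ and is not contained in it. Call the passage from $A$ to $A\cup K$ a *step*. With $u=|V(K)\cap V(A)|$, we have
$$\delta(A\cup K)-\delta(A)=|K\cap A|-1-d(u-3).$$
If $u=3$, this is zero and we call the step *regular*. Otherwise it is negative by strict balance, and hence at most $-1/(h-3)$. So $\delta(C)\le\delta(A)$ for all nonempty $A\subseteq C$, and it suffices to control the sign of $\delta(C)$.

Explore $C$ by steps from one edge, listing edges in order of arrival. Take a regular step whenever possible, choosing one whose shared edge is earliest in the list. Stop when $C$ is exhausted, when $\delta$ becomes negative, or after $T=\lceil\log n\rceil$ steps. Since $\delta$ starts at $3d-1$, there are $O_H(1)$ non-regular steps.

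The positions of the shared edges in regular steps form a nondecreasing sequence. Indeed, a copy that gives a regular step now did so at every earlier time at which its shared edge was present. In an exploration with $t\ge1$ steps, there are therefore $2^{O(t)}$ choices for these positions and for which steps are regular.

Given its shared edge, a regular step has $O_H(1)$ possibilities up to isomorphism. A non-regular step has at most $(ht+1)^h$. So there are at most $M^t$ isomorphism types of outcome, for some $M=M(H)\ge1$.

Write $p=cn^{-1/d}$, where $c\le c_0:=\exp(-4)/M$. An outcome $A$ with $t$ steps occurs in $\mathbb G$ with probability at most $c^tn^{\delta(A)/d}$. Hence:

- outcomes with $T$ steps contribute at most $n^3(Mc)^T=o(1)$;
- outcomes with $\delta<0$ contribute at most $n^{-1/(e-1)}\sum_{t\ge1}(Mc)^t=o(1)$;
- outcomes with $\delta=0$ contribute at most $\sum_{t\ge1}(Mc)^t$, which is $o(1)$ if $c\to0$. ∎

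*Proof of Theorem 1 from Theorem 2.* By the 1-statement, only the lower bound is needed. For this we may take $r=2$ and replace $H$ by a core with at least three edges.

This core is not a matching, since any two edges of a matching already form a core. So it has two intersecting edges, and strict balance gives $d>1/2$. A minimal $G\subseteq\mathbb G$ with $G\to(H)_2$ is a collage. By Lemma 4 and Theorem 2, a.a.s. there is no such $G$. ∎

## 3. Weights and removable sets

Sections 3–7 prove Theorem 2. Thus $e\ge3$ and $d>1/2$. A red/blue colouring is *good* if it has no monochromatic copy.

Let $G$ be an inclusion-minimal counterexample. Then $m(G)\le d$, with strict inequality if $d\le1$. Every proper subset of $G$ has a good colouring, but $G$ has none. We record three facts.

**(F1)** *$G$ is a collage, $|G|\ge2e-1$, and each edge of $G$ is the only common edge of some two copies.* The first two assertions are immediate. For the third, take a good colouring of the other edges and try both colours on the given edge.

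**(F2)** *If $h\ge5$, every vertex of $H$ has degree greater than $d$.* Deleting a vertex of degree $t$ gives $e-t-1<d(h-4)$ by strict balance, while $e-1=d(h-3)$.

**(F3)** *If $H$ has minimum degree at least two, then $G$ has minimum degree at least three.* Otherwise, give distinct colours to the edges at a vertex $x$ of degree at most two, and use a good colouring of $G-x$.

If $d\le1$, then $|G|<v(G)$, so $G$ has a vertex of degree at most two. By (F3), $H$ has a vertex of degree one. When $d=1$ this contradicts (F2), because $h=e+2\ge5$. Hence $d\ne1$.

Define $\rho$, $k$ and $D$ by the following table.

| | $\rho(A)$ | $k$ | $D$ |
|---|---|---|---|
| $d>1$ | $v(A)$ | $3$ | $d$ |
| $d<1$ | $v(A)-\lvert A\rvert$ | $2$ | $d/(1-d)$ |

In both cases $\rho$ is integer-valued and submodular, a single edge has $\rho=k$, and $D>1$. Put $s=\rho(H)$, and define the *weight*
$$w(A)=D\rho(A)-|A|.$$
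This is a positive multiple of $d\,v(A)-|A|$. It is submodular, and $w(A)\ge0$ for all $A\subseteq G$. If $d<1$, then $w(A)>0$ for all nonempty $A\subseteq G$.

By the definition of $m_3(H)$, for every nonempty $J\subseteq H$ we have
$$w(J)\ge w(H)=kD-1,\qquad \rho(J)\ge k,\qquad e-1=D(s-k).\tag{1}$$

**Lemma 5 (splitting).** *Let $f$ be an integer-valued submodular function on the subsets of a finite set $X$, with $|A|\le2f(A)$ for all nonempty $A$. Then $X$ has a 2-colouring in which $|A|\le f(B)$ whenever $A$ is nonempty and monochromatic and $A\subseteq B\subseteq X$.*

*Proof.* The function $g(A)=\min_{B\supseteq A}f(B)$ is nondecreasing and submodular, and $|A|\le2g(A)$ for nonempty $A$. We use two classical theorems.

- (Edmonds–Rota; see [13, §11.1].) The sets $I$ such that $|A|\le g(A)$ for all nonempty $A\subseteq I$ are the independent sets of a matroid.
- (Edmonds [5].) A matroid is a union of two independent sets if $|S|\le2\operatorname{rank}(S)$ for all $S$.

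It remains to check this rank inequality. Let $I$ be a maximal independent subset of $S$. Call a nonempty $T\subseteq I$ *tight* if $|T|=g(T)$. Intersecting tight sets have a tight union, so the maximal tight sets $T_i$ are disjoint.

For each $x\in S\setminus I$ there is $T\subseteq I$ with $g(T\cup\{x\})\le|T|$. This $T$ is nonempty, because $g(\{x\})\ge1$. So $T$ is tight and $g(T\cup\{x\})=g(T)$. Assign $x$ to the $T_i$ containing $T$.

By submodularity, adding all its assigned elements to $T_i$ does not increase $g$. The enlarged set thus has at most $2g(T_i)=2|T_i|$ elements. Summing gives $|S|\le2|I|$. ∎

A nonempty $F\subseteq G$ is a *flat* if $\rho(B)>\rho(F)$ whenever $F\subsetneq B\subseteq G$. For nonempty $A\subseteq G$, let $\operatorname{cl}(A)$ be inclusion-maximal among the supersets of $A$ that minimise $\rho$. It is a flat, and
$$\rho(\operatorname{cl}A)\le\rho(A),\qquad w(\operatorname{cl}A)\le w(A).$$

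The next lemma shows that a proper flat of small weight would yield a removable set of edges.

**Lemma 6.** *For every flat $F_0\ne G$ there is a flat $F\ne G$ with $w(F)\le w(F_0)$ such that $j=\rho(G)-\rho(F)$ satisfies*
$$1\le j\le s-k,\qquad |G\setminus F|\ge2(\lceil D\rceil-1)j+1.$$
*Consequently,*
$$w(F_0)\ge w(G)+2\lceil D\rceil-1-D.\tag{2}$$

*Proof.* Choose an inclusion-maximal flat $F\ne G$ with $w(F)\le w(F_0)$. Since $G$ is a collage, some copy $K$ shares an edge with $F$ and is not contained in it. Submodularity and (1) give
$$w(F\cup K)\le w(F),\qquad\rho(F\cup K)\le\rho(F)+s-k.$$
By maximality, $\operatorname{cl}(F\cup K)=G$. So $j\le s-k$, and $j\ge1$ because $F$ is a flat.

Put $a=\lceil D\rceil-1$, so that $a<D\le2a$. Suppose that $|G\setminus F|\le2aj$. Choose an inclusion-maximal $F'$ with
$$F\subseteq F'\subsetneq G,\qquad |G\setminus F'|\le2a(\rho(G)-\rho(F')).$$
On subsets of $X=G\setminus F'$, define $f(A)=a(\rho(F'\cup A)-\rho(F'))$. Then $|X|\le2f(X)$. For a nonempty $A\subsetneq X$, maximality gives $|X\setminus A|>2(f(X)-f(A))$, so $|A|\le2f(A)$.

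Colour $X$ by Lemma 5, and give $F'$ a good colouring. There is a monochromatic copy $K$. Put $A=K\cap X$, which is nonempty, and $J=K\cap F'$.

If $J=\emptyset$, we use $\rho(F')\ge\rho(F)$ to get
$$e\le f(X)\le aj\le a(s-k)<e.$$
If $J\ne\emptyset$, submodularity and (1) give
$$1\le|A|\le f(A)\le a(s-\rho(J))<D(s-\rho(J))\le|A|.$$
Both are impossible, so $|G\setminus F|\ge2aj+1$. Finally,
$$w(F)-w(G)=|G\setminus F|-Dj\ge(2a-D)j+1\ge2a-D+1,$$
which proves (2). ∎

## 4. The case $s\ge2k$

From now on put
$$a=\lceil D/2\rceil,\qquad \gamma=2a-D,\qquad b=as-e+1.$$
Then $a\le\lceil D\rceil-1<D$ and $0\le\gamma<2$.

The submodular function $f=a\rho-b$ equals $e-1$ on every copy. If Lemma 5 applied to it, $G$ would have a good colouring. So, whatever the value of $s$, some nonempty $A\subseteq G$ satisfies
$$|A|\ge2a\rho(A)-2b+1.\tag{3}$$

Suppose $s\ge2k$. By (1), $b=k\gamma-(D-a)(s-2k)\le k\gamma$. Therefore
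$$0\le w(A)\le\gamma(2k-\rho(A))-1,\tag{4}$$
and $\rho(A)<2k$. On the other hand,
$$D\rho(G)\ge|G|\ge2e-1=2D(s-k)+1>2kD.$$
So $\operatorname{cl}(A)\ne G$, and (2) gives
$$w(A)\ge2\lceil D\rceil-1-D\ge\max\{\gamma+1,\ D-1\}.\tag{5}$$
Together, (4) and (5) give $\gamma(2k-\rho(A)-1)\ge2$. Since $\gamma<2$, it follows that $\rho(A)\le2k-3$.

If $k=3$, then $A$ is a single edge. Now (4) reads $3D-1\le3\gamma-1$, contrary to $a<D$. If $k=2$, then $\rho(A)\le1$, so $|A|\ge2$ and $w(A)\le D-2$, contrary to (5).

Since $s>k$ by (1), two cases remain: $d>1$ with $h\in\{4,5\}$, and $d<1$ with $s=3$.

## 5. The case $d>1$, $h\le5$, $e\ge4$

We use two colourings.

- The *pentagon colouring* splits the graph $K_5$ into two 5-cycles.
- The *standard colouring* of the triples on six points is obtained by fixing a 5-cycle on five of the points and colouring each triple by the parity of the number of cycle edges it contains.

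In the standard colouring, **every 4-set has two triples of each colour**. Indeed, if the 4-set contains the sixth point, its triples contain $1,1,0,0$ or $2,1,1,0$ cycle edges. Otherwise they contain $2,2,1,1$.

We *represent* a 3-graph on five points by the graph formed by the complements of its edges. On any five points, each class of the standard colouring is represented by a 2-regular graph, that is, by a 5-cycle.

The *link* of a vertex $x$ is the graph of pairs that form an edge with $x$. Some vertex $x$ of $G$ has a link $L$ with at most $3d$ edges. If $L$ has a 2-colouring with no monochromatic copy of any link of $H$, then a good colouring of $G-x$ extends to $G$. This settles the first three cases below.

**Case $(h,e)\in\{(4,4),(5,9),(5,10)\}$.** Every link of $H$ contains a triangle: for $h=5$, it has at least five edges on four vertices by (F2). The graph $L$ has at most 13 edges, and a 6-chromatic graph has at least 15. So $L$ has a homomorphism to $K_5$, and we pull back the pentagon colouring.

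**Case $(h,e)\in\{(5,7),(5,8)\}$.** By (F2), every link of $H$ has at least four edges on four vertices, so it contains a 3-cycle or a 4-cycle. The graph $L$ has at most ten edges.

By Nash-Williams' theorem [10], $L$ splits into two forests unless some $u\ge2$ vertices span at least $2u-1$ edges. This exception forces $u=5$. In that event, use the pentagon colouring on these five vertices. At most one edge remains, and it lies in no cycle.

**Case $(h,e)=(5,5)$.** By (F2), $H$ is 3-regular. It is therefore represented by a 5-cycle, and all its links are paths with three edges. The graph $L$ has at most six edges.

If $L$ has maximum degree at most two, colour its paths and cycles alternately, with one repetition on each odd cycle. Otherwise colour red all edges at a vertex $u$ of degree at least three, and colour the rest blue. This works unless $u$ has degree three and the blue edges form a path $z_1z_2z_3z_4$.

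If an edge of that path has no end adjacent to $u$, recolour it red. If not, by symmetry one of the following holds.

- $N(u)=\{z_2,z_3,y\}$. Take the triangle $uz_2z_3$ as the red class.
- $N(u)=\{z_2,z_4,y\}$ with $y\ne z_3$. Take $\{z_1z_2,\,uz_2,\,z_3z_4\}$ as the red class.

In both cases each colour class has three edges and is either a triangle or disconnected.

**Case $(h,e)=(5,6)$.** Here (3) reads $|A|\ge4v(A)-9$. Since $|A|\le\min\{\binom{v(A)}3,\frac52v(A)\}$, the set $A$ has six vertices and 15 edges. Thus $w(A)=0$, and (2) forces $\operatorname{cl}(A)=G$. So $v(G)=6$, and the standard colouring is good.

**Case $(h,e)=(5,4)$.** Here (3) reads $|A|\ge2v(A)-3$. Since $|A|\le\min\{\binom{v(A)}3,\frac32v(A)\}$, the pair $(v(A),|A|)$ is $(5,7)$ or $(6,9)$. Thus $w(A)\le1/2$, and (2) forces $V(G)=V(A)$.

The standard colouring is then good unless $H$ is represented by a path with four edges, so assume that it is. No vertex lies in all edges of this $H$. Colouring the edges at a vertex $x$ red and the rest blue shows that $G-x$ contains a copy, for every $x$. Hence $v(G)=6$, $|G|=9$, and all degrees are at most five.

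All degrees are at least three by (F2) and (F3). So the degree sequence is $(5,5,5,4,4,4)$ or $(5,5,5,5,4,3)$.

If $x$ has degree $5$, $4$ or $3$, then $G-x$ contains at most $1$, $5$ or $9$ copies, respectively. The first two bounds are trivial. For the third, the graph representing $G-x$ has six edges on five vertices. It has a vertex of degree four or two vertices of degree three. Either way, at least six of its 15 four-edge subgraphs have a vertex of degree at least three, and so are not paths.

Thus $G$ contains at most 18 copies. Colour four uniformly chosen edges red and the other five blue. Each copy is monochromatic with probability $6/126=1/21$, so some such colouring is good.

## 6. Three edges on four vertices

Now $h=4$, $e=3$ and $d=2$. The three edges of $H$ share a vertex, its *apex*. The *shadow* of a 3-graph is the graph of all pairs contained in an edge. The shadow of $H$ is $K_4$.

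When a collage is grown from one edge, each step has one of two types.

- A *vertex step* adds one vertex and two edges.
- An *inner step* adds no vertex and one or two edges.

The quantity $2v(A)-|A|$ starts at 5. Vertex steps preserve it and inner steps decrease it. So a collage $C$ with $|C|\le2v(C)$ is grown with at most five inner steps.

For each vertex $x$ of $G$, join two edges through $x$ if they lie in a common copy. Split $x$ into one vertex for each connected class. Call the resulting 3-graph $G'$.

Every copy survives the splitting. Thus $G'\to(H)_2$, the 3-graph $G'$ is a collage, each of its edges lies in at least two copies, and $|G'|\le2v(G')$. Moreover, the edges at each vertex of $G'$ are connected through copies. Let $\Gamma$ be the shadow of $G'$.

**Claim.** $|E(\Gamma)|\le|G'|+v(G')-1$.

*Proof.* Suppose not, and fix a spanning tree of $\Gamma$. There are more non-tree edges of $\Gamma$ than edges of $G'$. By linear algebra, there is a nonzero antisymmetric integer function $\varphi$ on the oriented edges of $\Gamma$ that vanishes on the tree and satisfies
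$$\varphi(xy)+\varphi(yz)+\varphi(zx)=0\qquad\text{for all }xyz\in G'.$$
For a large prime $N$, define $G_N$ on $V(G')\times\mathbb Z_N$ by lifting each edge $xyz$ to the $N$ edges
$$\{(x,i),\ (y,i+\varphi(xy)),\ (z,i+\varphi(xz))\},\qquad i\in\mathbb Z_N.$$
The equation above makes this independent of the order of $x,y,z$.

Edges at $(x,i)$ correspond bijectively to edges at $x$. Each copy lifts to $N$ vertex-disjoint copies, as one sees by taking $x$ to be its apex. So the edges at each vertex of $G_N$ are connected through copies.

The shadow of $G_N$ is also connected: each layer $V(G')\times\{i\}$ contains the tree, and a nonzero value of $\varphi$ links all layers. Hence $G_N$ is a collage. It satisfies $|G_N|\le2v(G_N)$, each of its edges lies in at least two copies, and its maximum degree does not depend on $N$.

Grow $G_N$ from one edge. Call an edge of the current set *open* if it lies in at most one copy within that set.

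A vertex step creates exactly one copy, since a copy through the new vertex must use both new edges. So it adds two open edges and closes at most one. An inner step closes a number of edges bounded in terms of the maximum degree.

There are $Nv(G')-3$ vertex steps and at most five inner steps. For large $N$, an open edge therefore remains at the end, a contradiction. ∎

The claim gives $|E(\Gamma)|\le3v(G')-1$.

The vertex steps in a growth of $G'$ give a spanning subgraph of $\Gamma$, built from a triangle by repeatedly adding a vertex of degree three. This subgraph has $3v(G')-6$ edges, and at most $3u-6$ edges on any $u\ge3$ vertices. The graph $\Gamma$ has at most five further edges.

So every subgraph of $\Gamma$ has average degree below six, and $\Gamma$ has a proper vertex colouring with six colours. This maps the four vertices of each copy injectively to six points. Pulling back the standard colouring gives a good colouring of $G'$, a contradiction.

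## 7. The case $d<1$, $s=3$

Here $D=e-1\ge2$ is an integer, $\rho(A)=v(A)-|A|$, and $w(G)\ge1$. By (1), each $J\subseteq H$ with $|J|\ge2$ has $\rho(J)\ge3$. In particular $H$ is linear. By submodularity,
$$\rho(A\cup K)\le\rho(A)\quad\text{whenever a copy }K\text{ shares at least two edges with }A.\tag{6}$$

### 7.1. The case $D=2$

Now $H$ is the loose triangle: three edges meeting pairwise in three distinct *corners*. Also $|G|<\frac23v(G)$.

Call an edge of $G$ a *leaf* if it contains a vertex of degree one. Its other two vertices, its *ends*, are corners of every copy containing it. By (F1), they have degree at least three. No two leaves have the same pair of ends, since otherwise we could delete one, take a good colouring, and give it the colour of the other.

Call a vertex $x$ *special* if it has degree three and all its edges are leaves. Let $y_1,y_2,y_3$ be their other ends, and take a good colouring of $G-x$.

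Each pair $y_iy_j$ must lie in edges of both colours. Otherwise, give the missing colour to the leaves ending at $y_i$ and $y_j$, and give the other colour to the third leaf; this colouring is good. It follows that each $y_i$ has degree at least four in $G$ and lies in a non-leaf.

Let the vertices pay the edges containing them as follows.

- A non-leaf receives $1/2$ from each of its vertices.
- A leaf receives $1$ from its vertex of degree one.
- A leaf with a special end receives $1/3$ from that end and $1/6$ from the other.
- Any other leaf receives $1/4$ from each end.

Every edge receives exactly $3/2$. We check that every vertex pays at least $1$. This is clear for special vertices and for vertices of degree one. Each $y_i$ as above pays at least $1/2+3/6$. Any other vertex pays at least $1/4$ per edge; it lies in two non-leaves if its degree is two, and in at least one if its degree is three.

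Hence $v(G)\le\frac32|G|$, a contradiction.

### 7.2. The case $D\ge3$

Since $D\rho(G)>|G|\ge2D+1$, we have $\rho(G)\ge3$. By (2), every flat other than $G$ has weight at least $D$. Applying this to $\operatorname{cl}(A)$ shows that, for nonempty $A\subseteq G$,
$$\rho(A)\ge2,\qquad\text{and}\qquad\rho(A)=2\ \Longrightarrow\ |A|\le D.\tag{7}$$

Recall from Section 3 that $H$ has a vertex of degree one. It also has an edge containing no such vertex. Otherwise, removing one degree-one vertex from each edge would leave $D+1\ge4$ distinct pairs on $h-e=3$ vertices.

**Subcase $\rho(G)=3$.** Then $|G|\le3D-1$. Obtain $R$ from a copy by deleting an edge that has a vertex of degree one in that copy. Then $|R|=D$ and $\rho(R)=3$.

For $A\subseteq G\setminus R$, put $N(A)=V(A)\setminus V(R)$ and
$$\nu(A)=|N(A)|-|A|=\rho(R\cup A)-3.$$
This function is submodular, and it is nonnegative by (7). Call a nonempty $A$ *critical* if $\nu(A)=0$.

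By submodularity, distinct minimal critical sets $A,A'$ are disjoint. The inequality $\nu(A\cup A')\ge0$ then shows that $N(A)$ and $N(A')$ are disjoint too.

Form $Z$ by choosing one edge from each minimal critical set. Each edge of $Z$ has a vertex outside $V(R)$, and that vertex has degree one in $Z$. So $Z$ contains no copy. If $|Z|<D$, enlarge $Z$ within $G\setminus R$ to exactly $D$ edges; it still contains no copy.

Colour $Z$ blue and the rest red. A red copy $K$ has at most $D-1$ edges outside $R$, and so at least two in $R$. By (6), $K\setminus R$ is critical. It therefore contains an edge of $Z$, which is impossible. So the colouring is good.

**Subcase $\rho(G)\ge4$.** A *line* is a flat with $\rho=2$. A *plane* is a flat with $\rho=3$ that contains a copy. By (7), every edge lies in a line and every copy lies in a plane.

If $P,F$ are intersecting flats with $P\not\subseteq F$, then
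$$\rho(P\cap F)\le\rho(P)+\rho(F)-\rho(P\cup F)<\rho(P).$$
Together with (7), this has two consequences. First, the lines partition $G$, and every flat is a union of lines. Second, a plane shares at most one line with any flat not containing it, and in particular with any other plane. By (6) and (7), the edges of a copy lie in distinct lines.

Let $q\ge D+1$ be the largest number of edges in a plane. Apply Lemma 6 to such a plane to obtain $F$, and put $L=G\setminus F$. Here $j=1$, so
$$2D-1\le|L|=D+w(F)-w(G)\le4D-1-q.\tag{8}$$
In particular $q\le2D$. Fix a good colouring of $F$.

For each plane $P\not\subseteq F$, define its *block* to be its set of lines with one line omitted. If $P$ shares a line with $F$, omit that one. Blocks consist of lines in $L$, have size between $D$ and $2D-1$, and pairwise share at most one line.

Suppose a block has size $2D-1$. By (8), it covers $L$, and its plane $P$ consists of $L$ and one edge of $F$. There is no other block. Colour $L$ so that $P$ has $D$ edges of each colour; this gives a good colouring of $G$. So we may assume that all blocks have size at most $2D-2$.

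Every copy not contained in $F$ meets at least $D$ lines of some block. It therefore suffices to colour the lines in $L$ so that each block has at most $D-1$ lines of each colour. Suppose this is impossible, and take a minimal family $\mathcal B$ of blocks for which it is impossible.

Each block of $\mathcal B$ has at least $D$ lines lying in other blocks of $\mathcal B$. Otherwise we could colour the other blocks first and then complete this one. Thus $|\mathcal B|\ge D+1$. If $B$ is a largest block of $\mathcal B$, the family covers at least
$$|B|+(D-1)+(D-2)+\dots+1$$
lines.

If $|B|>D$, then $q\ge D+2$, and (8) gives $\binom{D+1}2+1\le3D-3$, which is false. So every block of $\mathcal B$ has size $D$, and we only need to make these blocks non-monochromatic. Now (8) gives $\binom{D+1}2\le3D-2$, so $D\le4$.

If $D=4$, there are at most ten lines, and hence at most $\lfloor45/6\rfloor=7$ blocks. A random colouring makes each block monochromatic with probability $1/8$, so some colouring works.

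If $D=3$, there are at most seven lines; add dummy lines to make exactly seven. A random split into three and four makes a given block monochromatic with probability $1/7$. So $\mathcal B$ has seven blocks and is the Fano plane, in which any two blocks meet.

By (8), $|L|=7$ and $q=4$. The seven planes are therefore copies $P_1,\dots,P_7$. Any two share exactly one edge, and it lies in both their blocks. So their union $U$ has 14 edges.

We have $\rho(P_1\cup P_2)\le4$. The four blocks avoiding the common edge of $P_1$ and $P_2$ each meet $P_1\cup P_2$ twice. Once their planes are added, the last block is covered as well. By (6), $\rho(U)\le4$. Hence $w(U)\le12-14<0$, a contradiction.

This completes the proof of Theorem 2. ∎

## 8. Proof of Theorem 3

**(a)** If $p=o(n^{-2})$, the expected number of cycles in the vertex–edge incidence graph of $\mathbb G$ is at most $\sum_{\ell\ge2}(n^2p)^\ell=o(1)$. So a.a.s. that graph is a forest.

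Root each component of $\mathbb G$ at a vertex, and colour each edge by the parity of its distance from the root in $\mathbb G$. Every monochromatic component is a star. Together with the 1-statement, this gives the threshold $n^{-2}$ when $H$ is not a disjoint union of stars.

Otherwise put $t=r(\Delta-1)+1$. If $p\ll n^{-2-1/t}$, then a.a.s. $\mathbb G$ also has maximum degree at most $t-1$. Colouring outwards from the roots, we can use each colour at most $\Delta-1$ times at each vertex.

If $p\gg n^{-2-1/t}$, the second moment method shows that a.a.s. $\mathbb G$ contains any fixed number of vertex-disjoint stars with $t$ edges. Each contains a monochromatic star with $\Delta$ edges. Enough of these have the same colour to contain $H$.

**(b)** Let $p=o(1/n)$, and apply Lemma 4 to the book with two edges. A.a.s. every tight component $C$ of $\mathbb G$ has $|C|<v(C)$.

Order the edges of $C$ so that each edge after the first shares a pair with an earlier edge. Choose one such pair as its *base*. Since $|C|<v(C)$, every edge after the first adds a new vertex, with at most one exception $g$. Before $g$ arrives, every triangle in the shadow is an edge. So at most two pairs of $g$ were covered earlier.

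Colour the first edge red. Colour each later edge oppositely to the first edge containing its base.

Suppose two edges other than $g$ have the same colour and share a pair. Then that pair is the base of both. So the monochromatic tight components of $C\setminus\{g\}$ are books. In its own colour, $g$ shares a pair only with the book on its own base and with at most one other of these books.

Thus every monochromatic tight component is a union of at most two books, and there is no monochromatic $H$. The 1-statement completes the proof. ∎

## References

1. Y. Alon, P. Morris, W. Samotij, *Two-round Ramsey games on random graphs*, arXiv preprint, 2023.
2. C. Bowtell, R. Hancock, J. Hyde, *Proof of the Kohayakawa–Kreuter conjecture for the majority of cases*, arXiv:2307.16760.
3. D. Conlon, *Combinatorial theorems relative to sparse sets*, arXiv:2608.01525.
4. D. Conlon, W. T. Gowers, *Combinatorial theorems in sparse random sets*, Ann. of Math. 184 (2016).
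5. J. Edmonds, *Minimum partition of a matroid into independent subsets*, J. Res. Nat. Bur. Standards 69B (1965).
6. E. Friedgut, E. Kuperwasser, W. Samotij, M. Schacht, *Sharp thresholds for Ramsey properties*, arXiv preprint, 2022.
7. E. Friedgut, V. Rödl, M. Schacht, *Ramsey properties of random discrete structures*, Random Structures Algorithms 37 (2010).
8. L. Gugelmann, R. Nenadov, Y. Person, N. Škorić, A. Steger, H. Thomas, *Symmetric and asymmetric Ramsey properties in random hypergraphs*, arXiv:1610.00935.
9. E. Kuperwasser, W. Samotij, Y. Wigderson, *On the Kohayakawa–Kreuter conjecture*, arXiv:2307.16611.
10. C. St. J. A. Nash-Williams, *Decomposition of finite graphs into forests*, J. London Math. Soc. 39 (1964).
11. R. Nenadov, Y. Person, N. Škorić, A. Steger, *An algorithmic framework for obtaining lower bounds for random Ramsey problems*, arXiv:1408.5271.
12. R. Nenadov, A. Steger, *A short proof of the random Ramsey theorem*, Combin. Probab. Comput. 25 (2016).
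13. J. Oxley, *Matroid Theory*, 2nd ed., Oxford University Press, 2011.
14. V. Rödl, A. Ruciński, *Lower bounds on probability thresholds for Ramsey properties*, in Combinatorics, Paul Erdős is Eighty, Vol. 1 (1993); and *Threshold functions for Ramsey properties*, J. Amer. Math. Soc. 8 (1995).
15. H. Thomas, PhD thesis, ETH Zürich, 2013 (as described in [2] and [8]).
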